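\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\K}{\mathbb K}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}\newcommand{\fn}{\mathfrak n}\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}\newcommand{\fh}{\mathfrak h}\newcommand{\fk}{\mathfrak k}
\newcommand{\fu}{\mathfrak u}\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\vect}{\mathfrak{vect}}\newcommand{\svect}{\mathfrak{svect}}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\un}{\underline N}\newcommand{\One}{\underline 1}
\newcommand{\ev}{{\bar 0}}\newcommand{\od}{{\bar 1}}\newcommand{\tG}{\widetilde G}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\MT}{MT}\DeclareMathOperator{\Hom}{Hom}
\numberwithin{equation}{section}
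\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}
\title{Simple Modular Lie Superalgebras of Bounded Toral Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the super version of the Kostrikin--Shafarevich conjecture in characteristics that are large compared with the toral rank. Over an algebraically closed field of characteristic $p>p_0(r)$, every restricted simple finite-dimensional Lie superalgebra of toral rank at most $r$ is the modular analog of a simple complex Lie superalgebra, finite-dimensional or vectorial. Without restrictedness, the only further possibilities are filtered deforms of algebras lying between a vectorial analog and its simple ideal. The proof begins with a finiteness theorem valid in all characteristics, including $2$ and $3$: the dimension of a simple Lie algebra is bounded in terms of $p$ and its absolute toral rank. The same holds for simple Lie superalgebras in every odd characteristic.
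\end{abstract}
\keywords{modular Lie superalgebra; toral rank; Cartan prolong; Kostrikin--Shafarevich conjecture}
\subjclass[2020]{17B50; 17B20; 17B66}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Background and notation}\label{S1}

\subsection{Main points}
\begin{enumerate}
\item[\textbf{1.}] For $p$ large compared with the toral rank, the restricted simple Lie superalgebras are among the expected analogs of the complex ones (Theorem~\ref{ThRes}).
\item[\textbf{2.}] In the same range, we identify all simple Lie superalgebras up to filtered deformation (Theorem~\ref{ThAll}).
\item[\textbf{3.}] For every $p$, the simple Lie algebras of a given absolute toral rank have bounded dimension. For odd $p$, so do the simple Lie superalgebras (Theorem~\ref{ThFin}).
\end{enumerate}

\subsection{Generalities}
The field $\K$ is algebraically closed of characteristic $p>0$. Lie (super)algebras over $\K$ are finite-dimensional, except for Cartan prolongs. For odd $p$, Lie algebras count as Lie superalgebras with zero odd part; for $p=2$, we consider only Lie algebras. Subalgebras and ideals are homogeneous with respect to parity. The last term of the derived series of $L$ is $L^{(\infty)}$. A \emph{section} is a quotient of a subalgebra. A \emph{filtered deform} of a graded algebra $G$ is a filtered algebra $L$ with $\gr L\simeq G$. We use the notation of \cite{BGLLS} for divided powers $\cO(m;\un)$ and for vectorial algebras, and $\One=(1,\dots,1)$.

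For a Lie algebra $A\subset\fgl(V)$, let $A_p$ be its closure under $p$th powers. Let $\MT(X)$ be the largest dimension of a torus in a restricted Lie algebra $X$. The \emph{(toral) rank} of a simple Lie superalgebra $L$ is $\MT((\ad_L L_\ev)_p)$. For Lie algebras this is the absolute toral rank. We call $L$ \emph{restricted} if $(\ad x)^p=\ad x^{[p]}$ is inner for each $x\in L_\ev$.

If a Lie algebra $A$ acts on $V$, let $\nu(A,V)$ be the least codimension of a subalgebra of $A$ acting on $V$ by nilpotent operators. We say that $A$ is \emph{$c$-small} if $\nu(\Der S,S)\le c$ for every simple section $S$ of $A$.

\subsection{Known facts on modular Lie algebras}
\begin{enumerate}
\item[(F1)] For a restricted ideal $I$ of a restricted Lie algebra $X$, we have $\MT(X)=\MT(I)+\MT(X/I)$. Simple sections of $X$ have rank at most $\MT(X)$. See \cite[Section~1.2]{S}.
\item[(F2)] A non-abelian minimal ideal of a Lie algebra has the form $S\otimes\cO(m;\One)$ with $S$ simple. Its algebra of derivations is $(\Der S\otimes\cO(m;\One))\oplus\vect(m;\One)$. See \cite{Bl}. We write $\fm$ for the maximal ideal of $\cO(m;\One)$.
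\item[(F3)] Let $X\subset\fgl(V)$ be restricted and irreducible, and let $V_\lambda\ne0$ be a joint eigenspace of an abelian ideal $J$. Then $X_\lambda=\{x\mid\lambda([x,J])=0\}$ is a subalgebra preserving $V_\lambda$, and $\dim V=p^{\codim X_\lambda}\dim V_\lambda$. See \cite[Section~5.7]{SF}.
\item[(F4)] For $p>3$, a simple Lie algebra $S$ is classical, Melikyan ($p=5$), or of Cartan type \cite{PS6}. In the last case it has a filtration with $X(m;\un)^{(\infty)}\subset\gr S\subset CX(m;\un)$. Here $X$ is one of $\vect$, $\svect$, $\fh$, $\fk$, and $CX$ is $X$ extended by the grading operator. The algebra $\Der X(m;\un)^{(\infty)}$ is spanned by $CX(m;\un)$ and the $\partial_j^{p^l}$ with $0<l<N_j$, and $\vect(1;N)$ has rank $N$ \cite[Chapter~7]{S}. The absolute toral rank of $\gr S$ is at most that of $S$ \cite{Sk}.
\item[(F5)] Let $p>5$, and let $H$ be a graded Lie algebra of depth at most $2$ and height greater than $2$. Suppose that $H_0$ is a direct sum of abelian and classical simple ideals, and that $H_{-1}$ is an irreducible $H_0$-module. Suppose also that $H_{-1}$ has zero centralizer in $H_{\ge0}$, and $H_1$ has zero centralizer in $H_{\le0}$. Then $X(m;\un)^{(\infty)}\subset H\subset CX(m;\un)$ with the standard grading. This is a special case of the Recognition Theorem \cite{BGP}.
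\end{enumerate}

\subsection{The complex vectorial Lie superalgebras}\label{ssC}
We use the classification of infinite-dimensional simple linearly compact Lie superalgebras over $\C$ (see \cite{K98,CaK,LS}) only through the following consequence. The data are collected in Section~\ref{STable}.

Each such superalgebra is the completion of a simple superalgebra $\fg=\bigoplus_{j\ge-q}\fg_j$ of polynomial vector fields on $\C^{m|n}$. The grading comes from integer degrees of the indeterminates, positive for the even ones, and the following hold.
\begin{enumerate}
\item[(C1)] Setting the odd indeterminates to zero maps $\fg_\ev$ onto $\bar\fg=\vect(m)$, $\svect(m)$, $\fh(m)$ or $\fk(m)$, graded by $w$ times the standard degree. We denote the kernel by $\fa$.
\item[(C2)] The negative part $\bar\fg_-$ lifts to a graded subalgebra $\fn\subset\fg_\ev$.
\item[(C3)] Either $\fg=\fk(m|n)$ with $m\ge3$ (the \emph{contact case}), or $\fn$ is abelian and lies in degree $-w$. In the latter case, if $m>1$, then $\fg_0$ contains $\mathfrak{sl}(m)$ or $\mathfrak{sp}(m)$ acting on $\fn$ as on the tautological module or its dual.
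\end{enumerate}
A graded algebra is \emph{transitive} if the centralizer of its negative part lies in its negative part. Our $\fg$ is transitive: an element of $\fg_{\ge0}$ commuting with $\fg_-$ generates an ideal inside $\fg_{\ge0}$.

\begin{Lemma}[finiteness properties of $\fg$]\label{LC}
The graded dual $\cM$ of $\fg$ is finitely generated over $U(\fn)$. The algebra $\fa_-$ acts nilpotently on $\fg$. In the contact case $\cM$ is free over $U(\fn)$. Otherwise $\cM$ is locally free on $\operatorname{Spec}U(\fn)\setminus\{0\}$.
\end{Lemma}
\begin{proof}
Filter all polynomial vector fields by powers of the ideal generated by the odd indeterminates. The finitely many quotients are graded free modules of finite rank over the polynomials in the even indeterminates. On each quotient, a section killed by $\fn$ is determined by its value at the origin. So $\dim\fg^{\fn}<\infty$, which gives the first assertion by the graded Nakayama lemma. The algebra $\fa$ acts on these quotients by module endomorphisms, and endomorphisms of sufficiently negative degree vanish. This gives the second assertion.

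In the contact case, $\fn$ acts on generating functions by invariant vector fields of the Heisenberg group, so $\cM$ is free. Otherwise the non-free locus is a proper closed cone. For $m>1$ it is stable under $\mathrm{SL}(m)$ or $\mathrm{Sp}(m)$. So in all cases it lies in $\{0\}$.
\end{proof}

\subsection{Modular analogs}\label{ssAn}
For each finite-dimensional simple complex Lie superalgebra (see \cite{K77}), fix a basis and a finitely generated ring $R\subset\C$ containing the structure constants. Its \emph{analogs} over $\K$ are obtained by applying homomorphisms $R\to\K$ to these constants.

Let $\fg$ be as in Section~\ref{ssC}. Since $U(\fg_-)$ is Noetherian, Lemma~\ref{LC} shows that $H^1(\fg_-;\fg)$ is finite-dimensional. So for some $d$, the algebra $\fg$ is the \emph{Cartan prolong} of $\fg_{\le d}$, i.e., the maximal transitive graded algebra with these components in degrees $\le d$. Fix such a $d$. Fix also a finitely generated ring $R\subset\C$ over which $\fg_{\le d}$ and $\fn$ are defined, large enough for all specializations to be transitive. Given $R\to\K$, let $P$ be the Cartan prolong of the specialization of $\fg_{\le d}$. For a homogeneous basis $e_1,\dots,e_m$ of $\fn$ over $\K$, define the \emph{analog with shearing vector $\un$} to be
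\[
\fg(\un):=\{x\in P\mid(\ad e_j)^{p^{N_j}}x=0\text{ for all }j\}.
\]
Continuous parameters, such as $\lambda$ in $\mathfrak b_\lambda(m)$, become elements of $\K$ under $R\to\K$. Our theorems hold however the choices above are made.

\section{Introduction: the state of the classification}

\subsection{Lie algebras}
Kostrikin and Shafarevich \cite{KS} predicted that, for large $p$, the simple Lie algebras come from the complex finite-dimensional and vectorial ones. The work of Block, Wilson, Strade and Premet settled the classification for $p>3$, see \cite{BW,PS6,S}.

For $p=2$ and $3$ no classification is known, and the examples are much more varied. Bouarroudj, Grozman, Lebedev, Leites and Shchepochkina \cite{BGLLS} survey them and construct many new ones for $p=2$. General results here concern very small ranks. Skryabin \cite{Sk} settled absolute toral rank $1$. Rank $2$ is Problem~1 of \cite{PS}; for $p=2$, Grishkov and Premet have announced a solution, see \cite{GZ}. For rank $3$ there are partial results, see \cite{BPQ}. To our knowledge, no bound on the dimension in terms of the rank was known in these characteristics.

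\subsection{Lie superalgebras}
Leites \cite[Conjecture~1]{Lei} conjectured that for $p>5$ the Kostrikin--Shafarevich procedure, applied to complex Lie superalgebras, yields all simple modular ones. In \cite[Section~3.3]{BGLLS} this is stated as the main goal of the super theory, in two parts. The restricted algebras should be the analogs with shearing vector $\One$. The others should arise from the analogs with arbitrary $\un$ by deformation.

Superalgebras with an indecomposable Cartan matrix are classified in \cite{BGL}, and the case $p=2$ is reduced to Lie algebras in \cite{BLLS}. For a fixed dimension and large $p$, the conjecture follows from \cite{K77} by the Lefschetz principle. That argument misses every vectorial algebra with an even indeterminate, because its dimension grows with $p$. Its rank stays bounded, so the setting of bounded rank includes all the expected series.

\section{Introduction, continued. Results, method and open problems}

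\subsection{The results}
\begin{Theorem}[restricted superalgebras]\label{ThRes}
For every $r$ there is a $p_0(r)$ with the following property. If $p>p_0(r)$, then every restricted simple Lie superalgebra of rank at most $r$ is isomorphic either to an analog of a finite-dimensional simple complex Lie superalgebra, or to $\fg(\One)^{(\infty)}$ for an infinite-dimensional simple complex vectorial Lie superalgebra $\fg$.
\end{Theorem}
\begin{proof}See Sections \ref{SLim}--\ref{SRes}.\end{proof}

\begin{Theorem}[arbitrary superalgebras]\label{ThAll}
For every $r$ there is a $p_0(r)$ with the following property. If $p>p_0(r)$, then every simple Lie superalgebra $L$ of rank at most $r$ either is an analog of a finite-dimensional simple complex Lie superalgebra, or has a filtration such that
\[
\fg(\un)^{(\infty)}\subset\gr L\subset\fg(\un)
\]
for an infinite-dimensional simple complex vectorial Lie superalgebra $\fg$ and some $\un$. Here $\fg(\un)^{(\infty)}$ is simple.
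\end{Theorem}
\begin{proof}See Sections \ref{SLim} and \ref{SGr}.\end{proof}

This has the same form as the definition of Cartan type in (F4).

\begin{Theorem}[finiteness in all characteristics]\label{ThFin}
Let $L$ be a simple Lie algebra in any characteristic $p>0$, or a simple Lie superalgebra in odd characteristic $p$. Suppose that its rank is at most $r$.
\begin{enumerate}
\item[(i)] $L$ has a proper subalgebra of codimension bounded in terms of $r$ alone.
\item[(ii)] $\dim L$ is bounded in terms of $p$ and $r$.
\end{enumerate}
\end{Theorem}
\begin{proof}See Sections \ref{SSub}--\ref{SFin}.\end{proof}

Thus, even for $p=2$ and $3$, the simple Lie algebras of a given absolute toral rank lie in finitely many algebraic families. For these two characteristics the proof uses no classification results.

\subsection{The method and its sources}
Theorem~\ref{ThFin} is a counterpart of the Brauer--Fowler theorem \cite{BF}. The even part, or the centralizer of a toral element, plays the role of the centralizer of an involution. We bound a codimension $a$ by a power of $\log a$. Inequalities of this type occur in the work of Block and Wilson \cite{BW} on Heisenberg subalgebras. The functional in Lemma~\ref{LDim} is modelled on Wilson's study of Cartan subalgebras \cite{W}.

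Since the bound in (i) does not depend on $p$, we can let $p\to\infty$. The limit is a simple linearly compact Lie superalgebra over $\C$. Larsen and Pink \cite{LP} treat finite simple groups of bounded rank by a limit argument in a similar spirit. The limit determines $\gr L$ only in degrees that are small compared with $p$. We recover the rest from the top component of $\gr L$. For restricted $L$ we then remove the deformation, using Spencer cohomology as in \cite{K74,ChK} together with the $p$th power map.

\subsection{Open problems}
\begin{enumerate}
\item The full conjecture asks for a $p_0$ independent of $r$. We do not prove this, and our $p_0(r)$ is ineffective.
\item We do not list the non-restricted filtered deforms allowed by Theorem~\ref{ThAll}.
\item Our bound in Theorem~\ref{ThFin}(ii) is very large. Is $\dim L\le p^{Cr}$ for an absolute constant $C$?
\end{enumerate}

\section{Subalgebras and their filtrations}\label{SSub}

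For a subalgebra $M$ of codimension $n$ in a Lie superalgebra $L$, set
\[
M_{(-1)}=L,\qquad M_{(0)}=M,\qquad M_{(j+1)}=\{x\in M_{(j)}\mid[x,L]\subset M_{(j)}\}.
\]
Then $[M_{(j)},M_{(l)}]\subset M_{(j+l)}$. The $M$-module $M_{(j)}/M_{(j+1)}$ embeds in $\Hom(L/M,M_{(j-1)}/M_{(j)})$. Hence
\begin{equation}\label{codim}
\codim M_{(j)}\le n+\dots+n^{j+1}\le(n+1)^{j+1}.
\end{equation}
Let $L$ be simple and $M\ne L$. The stable term of the chain is an ideal, so it is zero. Therefore \emph{an even element of $M$ that is nilpotent on $L/M$ is nilpotent on $L$}. This applies to all even elements of $M_{(1)}$.

\begin{Lemma}[comparison of filtrations]\label{LComp}
Let $M'$ be a maximal subalgebra of codimension $n$ in a simple Lie algebra $L$. Then $M_{(n^2+n+2)}\subset M'$ for every proper subalgebra $M$.
\end{Lemma}
\begin{proof}
The spaces $U_j=M_{(j)}+M'_{(1)}$ decrease and have codimension at most $n^2+n$. So $U_j=U_{j+1}$ for some $j$ with $1\le j\le n^2+n+1$. Both $M'$ and $M_{(j+1)}$ normalize $U_j$.

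Suppose that $M_{(j+1)}\not\subset M'$. Then $U_j$ is a nonzero ideal, so $U_j=L$ and $M'=(M'\cap M_{(j)})+M'_{(1)}$. Hence $M'$ acts on $L/M'$ by nilpotent operators. By Engel's theorem its normalizer is larger than $M'$. So $M'$ is a nonzero proper ideal, a contradiction.
\end{proof}

\begin{Lemma}[enlarging a nil subalgebra]\label{LOpen}
For every $c$ there is a $j$ with the following property. Let $A$ be a $c$-small Lie algebra, and let $C$ be a proper subalgebra consisting of $\ad$-nilpotent elements. Then $C_{(j)}$ lies in a proper subalgebra $U$ of codimension at most $j$. If, moreover, the simple sections of $A$ have dimension at most $c$, then $U$ can be taken to be an ideal.
\end{Lemma}
\begin{proof}
Factor out an ideal $J$ maximal subject to $C+J\ne A$. We may thus assume that $C+I=A$ for every nonzero ideal $I$. Let $I$ be a minimal ideal. Then $A/I$ is nilpotent. By (F2) there are three cases.

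\emph{Case 1: $I$ is abelian.} Both $C\cap I$ and the centralizer of $I$ in $C$ are ideals of $A$ contained in $C$, so they vanish. Since $[C_{(1)},I]\subset C\cap I$, we get $C_{(1)}=0$. The algebra $A$ is solvable; take for $U$ any ideal of codimension~$1$.

\emph{Case 2: $I=S\otimes\cO(m;\One)$ with $m>0$.} The normalizer $A'$ of $S\otimes\fm$ is proper and contains $I$. As $A/I$ is nilpotent, $A'$ lies in an ideal $U$ of codimension~$1$. Suppose that $x\in C_{(1)}\setminus A'$. The vector field part of $x$ does not preserve $\fm$. So there is an $f\in\fm$ with $[x,s\otimes f]\equiv s\otimes1$ modulo $S\otimes\fm$ for all $s\in S$. These brackets lie in $C$. Hence every element of $S$ is $\ad$-nilpotent, which is impossible. Thus $C_{(1)}\subset U$.

\emph{Case 3: $I=S$ is simple.} Choose a subalgebra $B\subset A$ of codimension at most $c$ acting on $S$ by nilpotent operators. By Engel's theorem, $B\cap S$ and $C\cap S$ are proper in $S$. Let $M'$ be a maximal subalgebra of $S$ containing $B\cap S$, and let $t=c^2+c+2$. By Lemma~\ref{LComp},
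\[
[B_{(t+1)},S]\subset(B\cap S)_{(t)}\subset M',\qquad[C_{(t+1)},S]\subset(C\cap S)_{(t)}\subset M',
\]
where the middle terms are computed in $S$. So the normalizer $U$ of $M'$ in $A$ contains $B_{(t+1)}$ and $C_{(t+1)}$. It is proper, and \eqref{codim} bounds its codimension.

If $\dim S\le c$, then $(C\cap S)_{(c)}=0$. In this case take for $U$ the centralizer of $S$. It is a proper ideal of codimension at most $c^2$ containing $C_{(c+1)}$.
\end{proof}

\section{Nil subalgebras of linear Lie algebras}\label{SNil}

\begin{Proposition}[a logarithmic bound]\label{PLog}
Let $A\subset\fgl(V)$ be $c$-small, with $\MT(A_p)\le r$. Then
\[
\nu(A,V)\le\gamma\,(1+\log_2\dim V)^6,
\]
where $\gamma$ depends only on $r$ and $c$.
\end{Proposition}
\begin{proof}
Put $\ell=\log_2\dim V$.

\emph{Step 1. If $V$ is irreducible and $\dim V>1$, then a subalgebra of codimension at most $c+7\ell^2$ preserves a nonzero subspace of dimension at most $\frac12\dim V$.}

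Let $Z$ be the scalars. Replacing $A$ by $A_p+Z$ does not change $[A,A]$, and so adds no simple sections. Thus we may assume that $A$ is restricted and contains $Z$. Let $J/Z$ be a minimal ideal of $A/Z$.

If $J$ is abelian, use (F3). Since $J\ne Z$, we have $V_\lambda\ne V$. Hence $1\le\codim A_\lambda\le\ell$ and $\dim V_\lambda\le\frac12\dim V$.

In the other cases it suffices to find a nonscalar operator $y$ whose centralizer in $A$ has codimension at most $c+7\ell^2$. Indeed, for an eigenvalue $\mu$, the kernel and the image of $y-\mu$ are nonzero, and one of them has dimension at most $\frac12\dim V$.

If $J/Z$ is abelian but $J$ is not, then $J$ is a Heisenberg algebra with center $Z$. If $\dim J=2k+1$, then $p^k\le\dim V$. The centralizer of any $y\in J\setminus Z$ has codimension at most $2k+1\le2\ell+1$.

Finally, let $J/Z=S\otimes\cO(m;\One)$. Then $p^m\le(\dim V)^2$, so $m\le2\ell$. Choose a subalgebra $\mathfrak b\subset\Der S$ of nilpotent operators with codimension at most $c$. The subalgebra
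\[
\mathfrak b\otimes1+\Der S\otimes\fm+\vect(m;\One)_{\ge1}
\]
acts on $J/Z$ by nilpotent operators and has codimension at most $c+m+m^2$. By Engel's theorem, its preimage $A'\subset A$ satisfies $[A',y]\subset Z$ for some $y\in J\setminus Z$. The centralizer of $y$ has codimension at most $c+m+m^2+1\le c+7\ell^2$.

\emph{Step 2. The irreducible case.} Apply Step~1 at most $\ell$ times, passing each time to an irreducible submodule. We obtain a vector $v\ne0$ whose annihilator $B$ has codimension $s\le\ell(c+7\ell^2)+1$. Let $V_j$ be the span of the products of at most $j$ elements of $A$ applied to $v$, and let $V_{-1}=0$. Induction on $j$ gives $BV_j\subset V_j$ and $B_{(1)}V_j\subset V_{j-1}$. The $V_j$ exhaust $V$, so $\nu(A,V)\le s+s^2$.

\emph{Step 3. The general case.} Choose composition factors of $V$ one at a time. Let $I$ be the kernel of $A_p$ on those already chosen. If $I$ contains a nonzero torus, this torus acts nontrivially on some composition factor; choose that factor next. By (F1), this lowers $\MT(I)$. After at most $r$ steps, $I$ consists of nilpotent operators. An element nilpotent on the chosen factors is then nilpotent on $V$. Intersect the subalgebras given by Step~2 for these factors.
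\end{proof}

\begin{Lemma}[derivations for $p>3$]\label{LDer}
If $p>3$ and $S$ is a simple Lie algebra of rank at most $r$, then $\nu(\Der S,S)$ is bounded in terms of $r$ alone.
\end{Lemma}
\begin{proof}
We use (F4). Classical algebras of rank at most $r$ have bounded dimension. So do the Melikyan algebras, since they contain $\vect(2;\un)$ and $p=5$.

Let $S$ be of Cartan type, and put $X=X(m;\un)^{(\infty)}$. Its rank is at most $r$. Its degree $0$ part contains a torus of dimension at least $(m-1)/2$. It also contains $\vect(1;N_j)$ for each $j$: use the divergence-free fields $f(x_j)\partial_j-f'(x_j)x_l\partial_l$, the generating functions $f(x_j)x_{j'}$ with $x_{j'}$ conjugate to $x_j$, or the generating functions $f(t)$. Hence $m\le2r+1$ and $N_j\le r$.

The space $\gr\Der S$ embeds in $\Der\gr S$. The latter embeds in $\Der X$, because $X=(\gr S)^{(\infty)}$ has zero centralizer in $\gr S$. By (F4), $(\Der X)_{\le0}$ has bounded dimension. So the derivations that raise the filtration of $S$ form a subalgebra of bounded codimension, and they are nilpotent.
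\end{proof}

\section{The finiteness theorem}\label{SFin}

In the next two statements $L$ is simple, and is one of the following:
\begin{itemize}
\item a Lie superalgebra with $L_\od\ne0$, graded by parity;
\item a Lie algebra with a nontrivial grading by $\Z/2$ or $\Z/3$.
\end{itemize}
Write $L=L_0\oplus L'$, where $L'$ is the sum of the components of nonzero degree. Put $a=\nu(L_0,L)$.

\begin{Lemma}[a small coadjoint orbit]\label{LOrb}
The algebra $L$ has a proper graded subalgebra of codimension at most $4a$. In particular, $a\ge1$.
\end{Lemma}
\begin{proof}
Let $\varphi\ne0$ be a functional supported on one component. The radical of the form $\varphi([x,y])$ is a graded subalgebra, and it is proper since $L=[L,L]$. So it suffices to find such a form of rank at most $4a$.

Let $B\subset L_0$ have codimension $a$ and act by nilpotent operators. Relabeling if necessary, assume that $L_1\ne0$. By Engel's theorem, $B$ kills some nonzero $\varphi\in L_1^*$. The pairing of $L_0$ with $L_1$ given by $\varphi$ has rank at most $a$. This settles the case of $\Z/2$, and the case of $\Z/3$ if $\varphi([L_2,L_2])=0$.

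Otherwise, the functionals $\varphi([z,\cdot\,])$ with $z\in L_2$ form a nonzero $B$-submodule of $L_2^*$. Choose a nonzero $\psi=\varphi([z,\cdot\,])$ killed by $B$. The space $L_1^\circ=\{x\in L_1\mid\varphi([x,L_0])=0\}$ has codimension at most $a$ in $L_1$. For $x,y\in L_1^\circ$,
\[
\psi([x,y])=\varphi([[z,x],y])+\varphi([x,[z,y]])=0.
\]
So the form of $\psi$ has rank at most $2a$ on $L_1$, and at most $2a$ on $L_0\oplus L_2$.
\end{proof}

\begin{Proposition}[control by the zero component]\label{PCen}
Suppose that $L_0$ is $c$-small and $\MT((\ad_LL_0)_p)\le r$. Then $L$ has a proper subalgebra of codimension bounded in terms of $r$ and $c$. If, moreover, the simple sections of $L_0$ have dimension at most $c$, this subalgebra can be chosen to contain $L_0$.
\end{Proposition}
\begin{proof}
Take $M$ from Lemma~\ref{LOrb}. The subalgebra $C=M_{(1)}\cap L_0$ acts on $L$ by nilpotent operators, and $C\ne L_0$ because $a\ge1$. Apply Lemma~\ref{LOpen} to $C\subset L_0$ to get $j$ and $U$. Then $M_{(j+1)}\cap L_0\subset C_{(j)}\subset U$, so $M_{(j+1)}\subset U\oplus L'$.

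Let $M'$ be the normalizer in $L$ of the nonzero proper subspace $U\oplus L'$. It is a proper subalgebra containing $U$ and $M_{(j+2)}$. By \eqref{codim}, $\codim M'\le(4a+1)^{j+3}$.

Elements of $U$ that are nilpotent on $L/M'$ are nilpotent on $L$. So Proposition~\ref{PLog}, applied to the image of $U$ in $\fgl(L/M')$, gives
\[
a\le j+\gamma\bigl(1+(j+3)\log_2(4a+1)\bigr)^6.
\]
This bounds $a$, and hence $\codim M'$. If $U$ is an ideal of $L_0$, then $L_0\subset M'$.
\end{proof}

\begin{Lemma}[from codimension to dimension]\label{LDim}
Let $L$ be a simple Lie algebra of rank at most $r$ with a maximal subalgebra $M'$ of codimension $n$. Then $\dim L$ is bounded in terms of $p$, $r$ and $n$.
\end{Lemma}
\begin{proof}
We first show that each regular element $x\in L$ lies in a proper subalgebra of bounded codimension. Let $H$ be the generalized null space of $\ad x$. It is a Cartan subalgebra, with at most $p^r$ weight spaces $L_\alpha$.

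Let $H^k$ be the last term of the lower central series $H=H^1\supset H^2\supset\cdots$ containing an element that is not nilpotent on $L$. The ideal $H^{k+1}$ kills every composition factor of the $H$-module $L$. So $H^k$ acts on each factor by scalars, and on some factor by a nonzero functional $\lambda$. This functional vanishes on the elements of $H^k$ that are nilpotent on $L$.

If $k=1$, put $f=\lambda$ and $b=0$. If $k>1$, choose $b\in H^{k-1}$ such that $f=\lambda([b,\cdot\,])$ is nonzero on $H$. In both cases $f([H,H])=0$. Extend $f$ by zero on the $L_\alpha$ with $\alpha\ne0$. The radical $M_x$ of the form $f([y,y'])$ is a proper subalgebra containing $H$.

Put $B=M'_{(1)}$. Suppose that $y\in L_\alpha$ and $y'\in L_{-\alpha}$, and that $y,y',[b,y],[b,y']$ all lie in $B$. Then $[y,y']$ and $[b,[y,y']]$ lie in $B$, so they are nilpotent, and $f([y,y'])=0$. Hence the pairing of $L_\alpha$ with $L_{-\alpha}$ has rank at most $4\codim B$. Thus $\codim M_x\le4p^r(n^2+n)$.

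Let $Q$ be the normalizer of $M'$ in $L_p=(\ad L)_p$. By Lemma~\ref{LComp}, $M'$ contains $W=(M_x)_{(n^2+n+2)}$, which has bounded codimension. The algebra $X=(\K\ad x)_p$ preserves $W$, and its kernel on $L/W$ lies in $Q$. So $X\cap Q$ has bounded codimension in $X$.

Regular elements are dense, so we can choose regular $x_1,\dots,x_n$ spanning $L$ modulo $M'$. By Jacobson's formula,
\[
L_p=(\ad M')_p+\sum_l(\K\ad x_l)_p.
\]
Hence $Q$ is a restricted subalgebra of bounded codimension in $L_p$. The simple $L_p$-module $L$ embeds in the coinduced module $\Hom_{u(Q)}(u(L_p),L/M')$, whose dimension is $np^{\codim Q}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThFin}]
\emph{Lie algebras.} By Lemma~\ref{LDim}, it suffices to prove (i). For $p>3$ it follows from Lemma~\ref{LDer}.

For $p=2$ and $3$ we induct on $r$. There are no simple algebras of rank $0$. A nonzero toral element $t\in L_p$ defines a nontrivial $\Z/p$-grading of $L$. Every simple section of $L_0$ is a section of $((\ad L_0)_p+\K t)/\K t$. By (F1), it has rank at most $r-1$, and so has bounded dimension. Now apply Proposition~\ref{PCen}.

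\emph{Superalgebras with $L_\od\ne0$.} The simple sections of $L_\ev$ have rank at most $r$. By Lemma~\ref{LDer} for $p>3$, and by the preceding paragraph for $p=3$, the algebra $L_\ev$ is $c$-small with $c$ depending only on $r$. So (i) follows from Proposition~\ref{PCen}.

For fixed $p$ these sections have bounded dimension. So the same proposition gives a proper subalgebra $M\supset L_\ev$ of bounded codimension $n$. Since $L/M$ is purely odd, $M_{(j)}/M_{(j+1)}$ embeds in the space of alternating $(j+1)$-linear maps from $\K^n$ to $\K^n$. Thus $\dim L\le n2^n$.
\end{proof}

\section{Passage from large $p$ to $\C$}\label{SLim}

\subsection{The limit}
Suppose that Theorem~\ref{ThRes} or~\ref{ThAll} fails for some $r$. Take counterexamples $L_i$ over fields $\K_i$ of characteristics $p_i\to\infty$. We will show that some $L_i$ satisfies the conclusion.

Each $L_i$ descends to a countable algebraically closed subfield. Descent preserves simplicity and restrictedness and does not raise the rank, and our conclusions survive field extension. So we may assume that the $\K_i$ are countable.

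Fix a non-principal ultrafilter; ``almost all $i$'' refers to it. The ultraproduct of the $\K_i$ is algebraically closed, of characteristic $0$ and of cardinality continuum. We identify it with $\C$. Every finitely generated ring $R\subset\C$ then acquires homomorphisms $R\to\K_i$ for almost all $i$. By \L o\'s's theorem, statements of linear algebra in a fixed dimension pass between $\C$ and almost all $\K_i$.

If $\dim L_i$ is constant for almost all $i$, the ultraproduct $L^*$ is a finite-dimensional simple complex Lie superalgebra. Almost all $L_i$ are then its analogs, and we are done. So assume that this is not the case.

By Theorem~\ref{ThFin}(i), there are maximal subalgebras $M_i\subset L_i$ of bounded codimension. Let $M^*$ be their ultraproduct. By \eqref{codim},
\[
\cL=\varprojlim_j L^*/M^*_{(j)}
\]
is an infinite-dimensional linearly compact Lie superalgebra. Its open subspaces correspond to ultraproducts of subspaces of the $L_i$. Hence $\cL$ has no proper open ideals, and the closure $\widehat M$ of $M^*$ is a maximal subalgebra containing no nonzero ideal.

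The algebra $\cL$ is simple. Indeed, a nonzero closed ideal $I$ satisfies $I+\widehat M=\cL$. So $I+\widehat M_{(j)}$ is an open ideal for each $j$, and $I$ is dense. Therefore $\cL=\prod_j\fg_j$ with $\fg$ as in Section~\ref{ssC}.

\subsection{Convention}
From now on we omit the index $i$, and all assertions are made for almost all $i$. ``Fixed'', ``bounded'' and $O(1)$ mean independent of $i$. In particular, $p$ exceeds any fixed number.

\subsection{The filtration of $L$}
For $j\le0$, the open subspace $\prod_{l\ge j}\fg_l$ corresponds to a subspace $L^j\subset L$. For $j>0$, set
\[
L^j=\{x\in L^{j-1}\mid[x,L^l]\subset L^{j+l}\text{ for all }l<0\}.
\]
The Jacobi identity and induction on $j+l$ give $[L^j,L^l]\subset L^{j+l}$. The intersection of the $L^j$ is a proper ideal, hence zero. The graded algebra $G=\gr L$ is transitive by construction.

Since $\fg$ is transitive, the same recursion produces $\prod_{l\ge j}\fg_l$ in $\cL$. So $G_{\le D}$ is the specialization of $\fg_{\le D}$ for every fixed $D$. We keep the names $\fn$ and $\fa_-$ for the corresponding subalgebras of $G_-$.

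By transitivity, $G$ embeds in the prolong $P$ of Section~\ref{ssAn}. Each fixed component of $P$ is the solution space of a linear system of bounded size. Hence $P_j=G_j$ for every fixed $j$, and we may enlarge $d$ and $R$ without changing $P$. The centralizer of $G$ in $P$ is zero: it lies in $G_-$, and $\fg$ has no center.

We write $ex$ for $[e,x]$ when $e\in\fn$. For a homogeneous basis $e_1,\dots,e_m$ of $\fn$, put $w_j=-\deg e_j$ and $z_j=(\ad e_j)^p$. The $z_j$ are commuting derivations of $P$. They kill each fixed $G_l$ for reasons of degree.

\begin{Lemma}[submodules of $P$]\label{LSubm}
Let $V\subset P$ be a nonzero graded subspace stable under each fixed $G_l$. Then $V$ contains each fixed $G_l$.
\end{Lemma}
\begin{proof}
By transitivity, $V\cap G_-\ne0$. So the ultraproducts of the components of $V$ form a nonzero ideal of $\fg$, which must be all of $\fg$.
\end{proof}

The next lemma concerns all degrees at once.

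\begin{Lemma}[uniform properties of $P$]\label{LUni}
After enlarging $d$, the following hold.
\begin{enumerate}
\item[(a)] $H^1(G_-;P)$ and $H^2(G_-;P)$ vanish in degrees greater than $d$.
\item[(b)] $P^{\fn}$ lies in bounded degrees, and products of sufficiently many (a fixed number of) elements of $\fa_-$ kill $P$.
\item[(c)] In the contact case, $P$ is a finite sum of shifted copies of the graded dual of $U(\fn)$.
\item[(d)] Otherwise, specialize a fixed basis $e_1,\dots,e_m$ of $\fn$. There is a complex of graded $\fn$-modules
\[
F^0\xrightarrow{\ \partial\ }F^1\xrightarrow{\ \partial\ }F^2,\qquad P=\ker\partial|_{F^0}.
\]
Each $F^l$ is a finite sum of copies of $\cO(m;\underline\infty)$ with fixed shifts, on which $e_j$ acts as the $j$th partial derivative. There are a fixed $\kappa$ and homogeneous $\fn$-linear maps $h_j\colon F^l\to F^{l-1}$, for $l=1,2$, such that
\begin{equation}\label{hom}
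\partial h_j+h_j\partial=e_j^\kappa\quad\text{on }F^1.
\end{equation}
\end{enumerate}
\end{Lemma}
\begin{proof}
Take the first three terms of graded resolutions of $\cM$ by finitely generated free modules, one over $U(\fg_-)$ and one over $U(\fn)$. Enlarge $R$ so that they are defined over $R$ and resolve the same module $\cM_R$. Both enveloping algebras have associated graded algebras that are finite over polynomial rings. By generic freeness, we may therefore assume that $\cM_R$ and the other cokernels are $R$-free. Then the resolutions remain exact over $\K$.

Let $F$ be the graded dual of $\cM_R\otimes_R\K$. The groups $H^l(G_-;F)$ with $l\le2$ lie in the degrees prescribed by the generators of the first resolution. Take $d$ larger than these. We have $F_{\le d}=G_{\le d}$, and the vanishing of $H^0$ and $H^1$ gives $F_j=Z^1(G_-;F)_j$ for $j>d$. This is the recursion that defines $P$. So $F\simeq P$ as $G_-$-modules, which proves (a).

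Parts (b) and (c) follow from Lemma~\ref{LC}, since $\cM_R\subset\cM$. For (d), Lemma~\ref{LC} shows that the second resolution splits over $\C$ after inverting $e_j$. Clear denominators in a contracting homotopy, enlarge $R$, specialize and dualize.
\end{proof}

\section{The graded algebra: proof of Theorem~\ref{ThAll}}\label{SGr}

\subsection{The shearing vector}
The space $\fu=\fa_-\oplus(G_\ev)_{\ge0}$ is a subalgebra of $G_\ev$ complementary to $\fn$. By the PBW theorem, the largest ideal of $G_\ev$ contained in $\fu$ is
\[
J=\{x\in G_\ev\mid U(\fn)x\subset\fu\}.
\]
Over $\C$ the same formula gives $\fa$. So $\bar G=G_\ev/J$ agrees with $\bar\fg$ in each fixed degree. It is transitive with negative part $\fn$, so all its degrees are multiples of $w$.

Divide the degrees by $w$. Transitivity holds by construction, and the other hypotheses of (F5) are inherited from $\bar\fg$. We conclude that $X(m;\un)^{(\infty)}\subset\bar G\subset CX(m;\un)$ for some $\un$.

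Let $e_1,\dots,e_m$ be the standard basis of the negative part of $X(m;\un)$, and put
\[
\tau=\sum_jw_j(p^{N_j}-1).
\]
The operators $(\ad e_j)^{p^{N_j}}$ kill $\bar G$. In the original grading, $\bar G$ has a nonzero component of degree at least $\tau-3w$. Hence the top component $G_{\rm top}$ of $G$ has degree at least $\tau-3w$.

The subspace $(\ad e_j)^{p^{N_j}}G$ is graded and stable under each fixed $G_l$. Its even part lies in $J$, so it does not contain $\fn$. By Lemma~\ref{LSubm}, it is zero. Thus
\[
G\subset\tG:=\fg(\un).
\]

\subsection{The simple ideal}
The algebra $U(\fn)$ acts on $\tG$ through its quotient by the central elements $e_j^{p^{N_j}}$. The degrees of this quotient lie between $-\tau$ and $0$. Every nonzero homogeneous element of $\tG$ is taken by $U(\fn)$ to a nonzero element of $P^{\fn}$. By Lemma~\ref{LUni}(b), the degrees of $\tG$ are therefore at most $\tau+O(1)$.

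It follows that $[\tG_l,G_{\rm top}]=0$ for all $l>0$. For $l$ above a fixed bound, the bracket lies above the top of $\tG$. For the remaining $l$ we have $\tG_l=G_l$, and the bracket lies above the top of $G$. By the PBW theorem,
\[
I=U(G_-)G_{\rm top}
\]
is an ideal of $\tG$, and $I\subset G$. By Lemma~\ref{LSubm}, $I\supset G_{\le0}$. So $\tG/I$ is nilpotent, and
\begin{equation}\label{sand}
G':=\tG^{(\infty)}\subset U(G_-)G_{\rm top}\subset G\subset\tG.
\end{equation}

By Lemma~\ref{LSubm}, the last nonzero term of the derived series of $\tG$ contains each fixed $G_l$. So it is not abelian, and it equals $G'$. The same lemma shows that a nonzero graded ideal of $G'$ contains $G_{\le0}$. The quotient by this ideal is nilpotent and perfect, hence zero. The lowest terms of an arbitrary ideal span a graded ideal of the same dimension, so $G'$ is simple. This proves Theorem~\ref{ThAll}.\qed

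\section{The restricted case: proof of Theorem~\ref{ThRes}}\label{SRes}

Let $L$ be restricted. If $E$ lifts $e_j$, then $(\ad E)^p=\ad E^{[p]}$ lowers the filtration by at most $q<p$. So $z_jG=0$, which forces $\un=\One$. Thus $\tG=\fg(\One)$ is the common kernel of the $z_j$, and $\tau=(p-1)\sum w_j$.

The map $e\mapsto(\ad e)^p$ is $p$-semilinear on $\fn$. We may therefore use the specialization of a fixed basis of $\fn$. We will construct an embedding $L\to\tG$ by successive approximation.

\subsection{Two lemmas}
For an even linear map $b\colon G\to P$, put $\delta b(x,y)=[bx,y]+[x,by]-b[x,y]$.

\begin{Lemma}[cocycles with values in $P$]\label{LCob}
Let $\omega\in Z^2(G;P)$ be even and homogeneous of degree $k>0$, with values in $P_{\ge D}$, where $D>d$. Then $\omega=\delta b$ for an even $b$ of degree $k$ with values in $P_{\ge D-q}$.
\end{Lemma}
\begin{proof}
If $k\le D$, then $\omega$ vanishes on $G_-\times G_-$, and we take $b=0$ on $G_-$. If $k>D$, then Lemma~\ref{LUni}(a) gives $b$ on $G_-$. Subtract $\delta b$ from $\omega$.

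Suppose that $\omega(G_-,G_{<l})=0$ for some $l\ge0$. For $x\in G_l$, the map $\omega(\cdot\,,x)$ is then a $1$-cocycle on $G_-$ of degree $l+k$. If $l+k\le D$, it is zero, and we put $b(x)=0$. Otherwise Lemma~\ref{LUni}(a) shows that it equals $[\,\cdot\,,b(x)]$ for a unique $b(x)\in P_{l+k}$. Subtract the coboundary and continue.

We arrive at $\omega(G_-,G)=0$. Now let $x,y\in G_{\ge0}$ be homogeneous. By the cocycle identity and induction on $\deg x+\deg y$, the element $\omega(x,y)$ commutes with $G_-$. It has positive degree, so it is zero.
\end{proof}

\begin{Lemma}[solving $z_jv=y_j$]\label{LPoin}
Let $y_j\in P_{k-pw_j}$ and $u_j\in P_{k-w_j}$ be even elements such that, for all $j$ and $l$,
\[
z_jy_l=z_ly_j,\qquad z_ju_l=-e_ly_j,\qquad\theta_j:=y_j+e_j^{p-1}u_j\in G'.
\]
Then there is an even $v\in P_k$ with $z_jv=y_j$ for all $j$. If $k<p-q$, we can take $v=0$.
\end{Lemma}
\begin{proof}
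If $k<p-q$, all the $y_j$ vanish. So let $k\ge p-q$.

The algebra $U(\fn)$ is free over the polynomial ring in the $e_j^p$. Hence every compatible system $z_jv=y_j$ is solvable in its graded dual. By Lemma~\ref{LUni}(c), this settles the contact case. In the other case it gives a solution $v\in F^0$ of degree $k$.

Let $C^l\subset F^l$ be the common kernel of the $z_j$. It is a sum of shifted copies of $\cO(m;\One)$, and $C^0\cap P=\tG$. The element $s=\partial v$ lies in $C^1$. It suffices to show that $s\in\partial C^0$, for then we can subtract an element of $C^0$ from $v$ to land in $P$. We may assume that $s\ne0$, so that $k\le\tau+O(1)$.

Put $T=\sum_le_l^\kappa\tG$ and $\Theta_j=e_j^{p-\kappa}h_j$.

\emph{Step 1: $\theta_j\in T$.} By the PBW theorem, $U(G_-)$ is spanned by products of an element of $U(\fn)$, an element of $U(\fa_-)$ and boundedly many odd elements. By \eqref{sand} and Lemma~\ref{LUni}(b), we get $G'\subset U(\fn)\tG_{\ge\tau-O(1)}$. But $\deg\theta_j\le\tau-pw+O(1)$. So only monomials in the $e_l$ of length at least $p-O(1)$ contribute to $\theta_j$. Each of them is divisible by some $e_l^\kappa$.

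\emph{Step 2: $\Theta_js'\in T$ for every $s'\in s+\partial C^0$.} For $u\in C^0$, equation \eqref{hom} gives
\[
\rho(u):=h_j\partial u-e_j^\kappa u\in\tG.
\]
Hence $\Theta_j\partial u=e_j^{p-\kappa}\rho(u)\in T$. Now take $u=u_j+e_jv$. It lies in $C^0$ by hypothesis, and $\partial u=e_js$. Therefore
\[
\Theta_js=e_j^{p-\kappa-1}h_j\partial u=e_j^{p-1}u+e_j^{p-\kappa-1}\rho(u)=\theta_j+e_j^{p-\kappa-1}\rho(u)\in T.
\]

\emph{Step 3: some $s'\in s+\partial C^0$ of degree $k$ is killed by all $e_l^\kappa$.} Suppose inductively that $s'$ is killed by $e_l^\kappa$ for $l<j$. By Step~2, $\Theta_js'=\sum_le_l^\kappa t_l$ with $t_l\in\tG$. Multiply componentwise by the divided power $x_j^{(p)}$, and set
\[
\tilde s=x_j^{(p)}s',\qquad\tilde t_l=x_j^{(p)}t_l.
\]
Then $z_j\tilde s=s'$ and $z_j\tilde t_l=t_l$, while the other $z$'s kill these elements. So $\partial\tilde s\in C^2$ and $\partial\tilde t_l\in C^1$.

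The element $s''=\Theta_j\partial\tilde s\in C^1$ is killed by $e_l^\kappa$ for all $l\le j$. By \eqref{hom}, $s'=z_j\tilde s=\partial\Theta_j\tilde s+s''$, and
\[
s'-s''=\partial\Bigl(\Theta_j\tilde s-\sum_le_l^\kappa\tilde t_l\Bigr)+\partial\sum_lh_l\partial\tilde t_l.
\]
Both elements to which the outer $\partial$ is applied lie in $C^0$. This completes the induction.

A nonzero element of $F^1$ killed by all the $e_l^\kappa$ has bounded degree. Since $k\ge p-q$, we get $s'=0$. Thus $s\in\partial C^0$. Finally, replace $v$ by its even part.
\end{proof}

\subsection{Successive approximation}
Consider even linear maps $\phi\colon L\to\tG$ that preserve the filtrations and induce the inclusion $G\subset\tG$. Say that $\phi$ has \emph{type $(k,D)$} if
\[
\phi[x,y]-[\phi x,\phi y]\in\tG_{\ge\max(D,\,j+l+k)}\quad\text{for all }x\in L^j,\ y\in L^l.
\]
Since $\cL=\prod\fg_j$, for every fixed $D$ there is a filtered linear isomorphism $\phi_1\colon L\to G$ of type $(1,D)$. Choose one, and put $E_j=\phi_1^{-1}(e_j)$ and $D_0=d+1+\sum w_j$. We will maintain the condition
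\begin{equation}\label{norm}
\phi(E_j)-e_j\in\tG_{\ge D_0}\quad\text{for all }j.
\end{equation}

\begin{Proposition}[one step]\label{PStep}
Let $\phi$ have type $(k,D)$ and satisfy \eqref{norm}, where $D>d$ is bounded and $k\ge1$ is arbitrary. Then adding to $\phi$ a suitable map with values in $\tG_{\ge D-q}$ gives a map of type $(k+1,D-2q)$.
\end{Proposition}
\begin{proof}
The part of degree $k$ of $\phi[x,y]-[\phi x,\phi y]$ is a cocycle $\omega\in Z^2(G;P)$. Write $\omega=\delta b$ by Lemma~\ref{LCob}. The map $\psi=\phi+b\circ\phi_1\colon L\to P$ satisfies the estimates of type $(k+1,D-2q)$. It remains to arrange that $b$ takes values in $\tG$.

Since $G'\supset G_{\le0}$, the subspace $G'+\tG_{\ge k-2q}$ is an ideal of $\tG$ with nilpotent quotient. The map $\phi$ induces a homomorphism from the perfect algebra $L$ to this quotient. Hence
\begin{equation}\label{perf}
\phi(L)\subset G'+\tG_{\ge k-2q}.
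\end{equation}

Fix $j$ and write $\phi(E_j)=e_j+e'$. The degrees of $\tG$ are at most $\tau+O(1)$, so \eqref{norm} implies that $(\ad e')^p$ kills $\tG$. So does $z_j$. By Jacobson's formula, $(\ad\phi(E_j))^p=\ad Y$ on $\tG$, where $Y$ is a sum of commutators involving $e_j$. In particular, $Y\in G'$.

Let $x\in L^l$ have class $\bar x\in G_l$. Modulo $P_{>l+k-pw_j}$ we have
\begin{align*}
[\phi(E_j^{[p]}),\phi x]&\equiv\psi\bigl((\ad E_j)^px\bigr)\equiv(\ad\psi E_j)^p\,\psi x\\
&\equiv[Y,\phi x]+z_jb(\bar x)+[e_j^{p-1}b(e_j),\bar x].
\end{align*}
The first congruence holds because $E_j^{[p]}\in L^{-q}$ and $q<pw_j$. The second uses the estimate for $\psi$ a total of $p$ times. The third is the expansion to first order in $b$; higher-order terms have larger degree because $k>0$.

The centralizer of $G$ in $P$ is zero. So $\phi(E_j^{[p]})-Y$ has no components of degree less than $k-pw_j$. Let $\theta_j$ be its component of degree $k-pw_j$. By \eqref{perf}, $\theta_j\in G'$. Setting $u_j=b(e_j)$ and $y_j=\theta_j-e_j^{p-1}u_j$, we obtain
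\[
z_jb(x)=[y_j,x]\quad\text{for all }x\in G.
\]
Taking $x=e_l$ gives $z_ju_l=-e_ly_j$. Applying $z_l$, and using the triviality of the centralizer again, gives $z_ly_j=z_jy_l$.

Lemma~\ref{LPoin} now provides $v\in P_k$ with $z_jv=y_j$. The map $b-\ad v$ has the same coboundary as $b$, and it takes values in $\tG$. These values have degree at least $D-q$, because $v=0$ unless $k\ge p-q$. Use $b-\ad v$ in place of $b$.
\end{proof}

Start from $\phi_1$, with $D$ fixed and so large that $D\ge D_0+q$ still holds after $D_0+3q$ steps. From then on, every map of type $(k,D)$ is automatically of type $(k,D_0+q)$, since $k-2q\ge D_0+q$. So we can always apply Proposition~\ref{PStep} with $D\ge D_0+q$. All corrections have degree at least $D_0$, and \eqref{norm} is preserved. The thresholds for $p$ in the proposition do not depend on $k$.

Once $k-2q$ exceeds the top degree of $\tG$, the map $\phi$ is a homomorphism. It is injective because it is injective on $\gr L$. Its image is perfect, and so lies in $G'$. By \eqref{sand}, $\dim L=\dim G\ge\dim G'$. Hence $L\simeq G'=\fg(\One)^{(\infty)}$, which proves Theorem~\ref{ThRes}.\qed

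\section{Table}\label{STable}

The table gives the data of Section~\ref{ssC} for the algebras listed in \cite{K98,CaK}, with the names used there and in \cite{BGLLS}. Where necessary, one passes to the simple derived algebra. The pericontact indeterminates are $q_j$ (even), $\xi_j$ and $\tau$ (odd).

\begin{center}\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|c|}\hline
$\fg$&degrees of the indeterminates&$\bar\fg$&$w$\\\hline
$W$, $S$: $\vect(m|n)$, $\svect(m|n)$&all $1$&$\vect(m)$ or $\svect(m)$&$1$\\
$H$: $\fh(m|n)$&all $1$&$\fh(m)$&$1$\\
$K$: $\fk(m|n)$, $m\ge3$&$t$: $2$; the rest: $1$&$\fk(m)$&$1$\\
$K$: $\fk(1|n)$&$t$: $2$; the rest: $1$&$\vect(1)$&$2$\\
$HO$: $\mathfrak{le}(m)$&all $1$&$\vect(m)$&$1$\\
$SHO$: $\mathfrak{sle}(m)$&all $1$&$\svect(m)$&$1$\\
$KO$, $SKO$: $\fm(m)$, $\mathfrak b_\lambda(m)$&$\tau$: $2$; the rest: $1$&$\vect(m)$ or $\svect(m)$&$1$\\
$SHO^\sim(m,m)$&even: $1$; odd: $0$&$\svect(m)$&$1$\\
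$SKO^\sim(m,m+1)$&$q_j$: $m+1$; $\xi_j$: $-1$; $\tau$: $m$&$\vect(m)$&$m+1$\\
$E(4,4)$: $\mathfrak{vas}(4|4)$&all $1$&$\vect(4)$&$1$\\
$E(1,6)$: $\mathfrak{kas}(1|6)$&consistent grading&$\vect(1)$&$2$\\
$E(3,6)$, $E(3,8)$: $\mathfrak{vle}(3|6)$, $\mathfrak{mb}(3|8)$&consistent grading&$\vect(3)$&$2$\\
$E(5,10)$: $\mathfrak{kle}(5|10)$&consistent grading&$\svect(5)$&$2$\\\hline
\end{tabular}
\end{center}

For $K$, the algebra $\fn$ is the even part of $\fg_-$. For $KO$, $SKO$ and $SKO^\sim$, it is spanned by the fields with generating functions $\xi_1,\dots,\xi_m$. For the consistent gradings, $\fn=\fg_{-2}$. In the remaining cases it is spanned by the even partial derivatives.

\end{document}
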